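\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\title{Mean convex level set flows that never become smooth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of White, the level set flow of a mean convex domain in a manifold of dimension at most seven is smooth after a finite time. We show that this fails in every dimension $n\geq 9$, and that it cannot be repaired by perturbing the initial domain. Every closed $n$-manifold has a smooth metric and a mean convex ball whose flow has singularities at arbitrarily large times and Betti numbers tending to infinity. The same holds for an open set of initial domains. Any sequence $t_j$ with $t_j/\log j\to\infty$ can be made to consist of singular times from some index on. The topology can grow at any subexponential rate, whereas the estimates of Haslhofer and Hershkovits limit its persistent part to exponential growth.
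\end{abstract}

\section{Introduction}

Consider a closed Riemannian manifold $N$ of dimension $n$ and a mean convex domain $K_0\subset N$, by which we mean a compact domain whose boundary is smooth and has positive mean curvature. Its level set flow $\{K_t\}_{t\geq0}$ \cite{CGG,ES,Ilm92} is strictly decreasing: $K_{t'}\subset \operatorname{Int}K_t$ for $t'>t$. A time is regular if near that time the sets $K_t$ are smooth domains moving smoothly, and singular otherwise. We write $K_\infty=\bigcap_t K_t$.

On bounded time intervals the singularities are well understood. White \cite{Whi00,Whi03,Whi15} bounded the size of the singular set, and proved that blowup limits are convex if $n\leq 7$ or if the ambient space is Euclidean; see also \cite{HK}. Ding \cite{Ding} obtained convexity in general manifolds when $\partial K_\infty$ is smooth, and Haslhofer and Hershkovits \cite{HH} obtained it without any assumption. Their estimates degenerate exponentially as $t\to\infty$, so they do not say whether the flow ever stops forming singularities.

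In low dimensions it does stop. White \cite[Sec. 11]{Whi00} showed that $\partial K_\infty$ is a stable minimal hypersurface whose singular set has dimension at most $n-8$, and that the flow converges smoothly away from this set. So for $n\leq7$ the singular times are bounded, and the topology of $K_t$ stabilizes. There are good reasons to hope for the same in all dimensions. The flow approaches its limit from one side, and every minimizing cone can be approximated from either side by smooth minimal hypersurfaces \cite{HS,Wan24}. One might at least expect it for generic $K_0$, since Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} recently proved that a generic mean convex flow in $\R^n$ has only finitely many singularities, for every $n$.

We show that both expectations are false. Homology is singular homology with rational coefficients.

\begin{theorem}[Singularities at arbitrarily large times]\label{thm_main}
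Let $N$ be a closed manifold of dimension $n\geq9$, and let $t_j$ be positive numbers with $t_j/\log j\to\infty$. Then there are a smooth metric on $N$, a mean convex domain $K_0\subset N$ diffeomorphic to a ball, and an index $j_0$, with the following properties.
\begin{enumerate}
\item Every $t_j$ with $j\geq j_0$ is a singular time of the level set flow $\{K_t\}$.
\item For every $t$, the map $H_4(K_\infty)\to H_4(K_t)$ has rank at least $\#\{j\geq j_0 : t_j<t\}$.
\item $K_t$ lies within distance $Ce^{-ct}$ of $K_\infty$, for some $c>0$ and $C<\infty$.
\end{enumerate}
\end{theorem}

For instance, if $t_j=\sqrt j$, then the lengths of the time intervals on which the flow is smooth tend to zero. By \cite{HH}, all these singularities have round spheres or cylinders as tangent flows.

Our second theorem describes how fast topology can be created. We count only the classes that persist for a unit of time, and set
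\[
\beta(t)=\rank\big(H_*(K_{t+1})\to H_*(K_t)\big).
\]

\begin{theorem}[Growth of topology]\label{thm_growth}
Every mean convex level set flow in a closed manifold satisfies $\beta(t)\leq Ce^{Ct}$ for some $C=C(K_0)$. Conversely, let $\gamma$ be a positive increasing function with $\log\gamma(t)=o(t)$. Then every closed manifold of dimension $n\geq9$ has a smooth metric and a mean convex ball whose flow satisfies $\beta(t)\geq\gamma(t)$ for all large $t$.
\end{theorem}

The upper bound is a quick consequence of \cite{HH}. The new content is that no subexponential bound holds.\\

\noindent\textbf{Applications.} The second assertion of Theorem \ref{thm_main} passes to every set lying between $K_\infty$ and $K_t$. So the singularities cannot be perturbed away, and the theorem of \cite{DHS} does not extend to general ambient manifolds.

\begin{corollary}[Failure of generic finiteness]\label{cor_generic}
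In the situation of Theorem \ref{thm_main}, let $K'$ be any compact set with $K_\infty\subset K'\subset K_0$. Then its level set flow satisfies $\dim H_4(K'_t)\to\infty$, and its singular times are unbounded. In particular, there is a nonempty open set of mean convex initial domains all of whose flows have infinitely many singularities.
\end{corollary}

In Euclidean space, a mean convex flow can be replaced by an approximate flow with finitely many surgeries \cite{Sze26}, and its arrival time can be replaced by a Morse function \cite{BSW}. In our examples no finite description of this kind exists, even if one gives up the evolution equation.

\begin{corollary}[No finite Morse resolution]\label{cor_morse}
In the situation of Theorem \ref{thm_main}, every proper smooth function $K_0\setminus K_\infty\to[0,\infty)$ has an unbounded set of critical values.
\end{corollary}

\begin{remark}
Our metrics are not real analytic, and the construction needs a limit with nonisolated singularities. It says nothing about $n=8$ or about generic metrics. Nor does it decide whether mean convex flows in $\R^n$ have finitely many singular times, which Fang, Han and Wang \cite{FHW} proved for $n=3$. Tsiamis \cite{Tsi} has used smooth metrics to prescribe the singular set of a noncompact mean convex flow at its first singular time. Our mechanism is different: the singularities are forced by the limit at infinite time, which is why they survive changes of the initial domain.
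\end{remark}

\noindent\textbf{Outline.} We start from a minimal hypersurface that looks like the product of the Simons cone and a line. Over each of infinitely many disjoint intervals of the line, we pull the hypersurface slightly off the axis. The enclosed region $\Omega$ then contains one essential $4$-sphere for each interval. The idea of solving the minimal surface equation in a thin cusp, cutting off, and absorbing the error into the metric is due to Simon \cite{Sim23}, who used it to prescribe the singular sets of stable minimal hypersurfaces; see also \cite{Liu}. We need a version in which each interval has its own amplitude, with continuous dependence and scale invariant estimates. Section \ref{sec_limit} gives a direct construction.

The main issue is to show that a flow converges to $\Omega$. Linear stability does not settle this. The flow starts on the side that contains the axis and has to cross the axis infinitely often, so it is never a graph over $\partial\Omega$. In Section \ref{sec_attract} we prove exponential convergence, uniformly in the amplitudes, by an induction on scales. Outside a thin tube around the axis we use a barrier that decays like $r^{-5/2}$. This is faster than the rate $r^{-2}$ at which the leaves of the minimal foliation around the cone approach one another. A Liouville theorem therefore controls the flow inside the tube, regardless of its singularities.

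In Section \ref{sec_initial} we construct the initial ball. In Section \ref{sec_times} we show that the time at which the $j$-th sphere becomes essential depends continuously on the amplitudes, and we prescribe all these times at once by a fixed point argument.

\section{Existence of the limit domains}\label{sec_limit}

In this section we construct the ambient metrics and the sets that will turn out to be $K_\infty$.

We first fix notation. Write $x=(x',x'')\in\R^4\times\R^4$, $p=|x'|$, $q=|x''|$ and $r=|x|$. \emph{Invariant} means invariant under $O(4)\times O(4)$. The normal $\nu$ points outward, and $H=\Div\nu$. The normal graph of a function $u$ over a hypersurface has mean curvature
\begin{equation}\label{eq_graph}
H-Lu+Q(u),\qquad L=\Delta+|A|^2+\operatorname{Ric}(\nu,\nu).
\end{equation}
A hypersurface is \emph{regular at scale $r$} if, for a fixed $c>0$ and each of its points $X$, it is a single graph with uniformly bounded derivatives once the ball $B(X,cr(X))$ is dilated to unit size. We write $|u|_k$ and $|u|_{k,1/2}$ for the $C^k$ and $C^{k,1/2}$ norms on this dilated ball. The values of $u$ are not rescaled. On such a hypersurface, and for functions whose norms are small compared to $r$,
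\begin{equation}\label{eq_Q}
|Q(u)|\leq Cr^{-3}|u|_2^2,\qquad |Q(u)-Q(v)|_{0,1/2}\leq Cr^{-3}\big(|u|_{2,1/2}+|v|_{2,1/2}\big)|u-v|_{2,1/2}.
\end{equation}

Let $E_0=\{p\leq q\}$. Its boundary $\cC$ is the Simons cone, on which
\begin{equation}\label{eq_cone}
Lr^{-a}=(a-2)(a-3)r^{-a-2}.
\end{equation}
We use the following classical facts \cite{BDG,HS}; for the expansion see also \cite{Sze20}. There is a smooth, connected, invariant minimal hypersurface $S$ whose dilates foliate $\{p<q\}$. The Jacobi field $f=|x\cdot\nu|$ on $S$ is positive. Outside a compact set, $S$ is the normal graph over $\cC$ of a function $-r^{-2}+O(r^{-3})$, and hence $f=3r^{-2}+O(r^{-3})$. Here, on $S$ and on $\cC$, the notation $u=O(r^m)$ means that $|u|_k\leq C_kr^m$ for all $k$. For $\ell>0$ let $E_\ell\subset E_0$ be the closed region bounded by $\ell S$, and put $E_\infty=\emptyset$.

For small $\eps>0$, for $\theta\in[0,\eps^3]$ and for $|y|<1$ we define
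\[
\ell(y)=\theta e^{-1/(1-y^2)},\qquad h(y)=\eps(1-y^2)^2,\qquad V=\{(x,y): |y|<1,\ r<h(y)\}.
\]
We set $\ell(y)=0$ for $|y|\geq1$. Note that $\ell\leq\eps^2h$ and $|\ell'|\leq\eps$. Constants are independent of $\eps$ and $\theta$ unless indicated.

\begin{theorem}\label{thm_local}
For small $\eps$ and $\theta\in[0,\eps^3]$ there are a closed region $\Omega_\theta\subset\R^8\times\R$, a smooth function $\varphi_\theta$ on $\R^9$, and a smooth function $\psi_\theta$ on $M_\theta=\partial\Omega_\theta\cap\{r>0\}$, such that:
\begin{enumerate}[label=(\alph*)]
\item Outside $V$, and everywhere if $\theta=0$, we have $\Omega_\theta=E_0\times\R$, $\varphi_\theta=0$ and $\psi_\theta=r^{-5/2}$.
\item $M_\theta$ is regular at scale $r$, and is minimal for the metric $e^{2\varphi_\theta}(dx^2+dy^2)$. The map $\theta\mapsto\varphi_\theta$ is continuous in $C^\infty$, and $\|\varphi_\theta\|_{C^k}\leq C(k,\eps)\theta^3$.
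\item For each $y$, every point $x$ of the slice $\{x:(x,y)\in\Omega_\theta\}$ lies within $C\eps|x|$ of $E_{\ell(y)}$, and vice versa.
\item $\psi_\theta\geq cr^{-5/2}$, $|\psi_\theta|_2\leq Cr^{-5/2}$, and $L\psi_\theta\leq-cr^{-2}\psi_\theta$ in the Euclidean metric.
\end{enumerate}
\end{theorem}

Our barriers are built from two functions on $S$.

\begin{lemma}\label{lem_leaf}
There are smooth invariant functions $u_1\geq0$ and $u_2>0$ on $S$ with
\begin{align*}
Lu_1&=f/r, & u_1&=\tfrac32r^{-1}+O(r^{-3/2}),\\
Lu_2&=-\tfrac1{12}fr^{-5/2}, & u_2&=r^{-5/2}+O(r^{-3}).
\end{align*}
\end{lemma}

\begin{proof}
Let $s$ be arclength along the profile curve of $S$, measured from $p=0$, and let $m=p^3q^3f^2$. Since $Lf=0$, we have $L(f\chi)=fm^{-1}(m\chi')'$ for invariant functions $\chi$. Define
\[
u_1=f\int_0^s\frac1{m(\sigma)}\int_0^\sigma \frac mr\,d\sigma'\,d\sigma,\qquad
u_2=\frac f{12}\int_s^\infty\frac1{m(\sigma)}\int_0^\sigma mr^{-5/2}\,d\sigma'\,d\sigma .
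\]
These functions solve the equations where $p>0$. They are bounded near the orbit $p=0$, which has codimension four, so they are smooth there too. The expansions follow from $r=s+O(1)$ and $m=cr^2+O(r)$.
\end{proof}

Let $\theta>0$. Our approximate solution is
\[
\Sigma=\{(x,y): |y|<1,\ x\in\ell(y)S,\ r\leq h(y)\}.
\]
On $\Sigma$ we have $r\geq c\ell$, and the function $f_\ell=\ell f(x/\ell)$ is comparable to $\ell^3r^{-2}$.

\begin{lemma}\label{lem_approx}
$\Sigma$ is regular at scale $r$ up to its boundary, and $|H_\Sigma|_k\leq C_k\eps f_\ell/(rh)$. If $v=O(r^m)$ on $S$ and $u=\ell^ah^bv(x/\ell)$, then
\begin{equation}\label{eq_freeze}
\big|Lu-\ell^{a-2}h^b(Lv)(x/\ell)\big|\leq C(a,b,v)\,\frac{\eps}{rh}\,\ell^ah^b(r/\ell)^m .
\end{equation}
\end{lemma}

\begin{proof}
The $k$-th derivatives of $\log\ell$ and $\log h$ are bounded by $C_k(1-y^2)^{-2k}=C_k(\eps/h)^k$. Fix $X=(x_0,y_0)\in\Sigma$. On $B(X,cr)$, the functions $\tau=\log(\ell(y)/\ell(y_0))$ and $\log(h(y)/h(y_0))$ therefore have scaled $C^k$ norms at most $C_k\eps r/h$.

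For small $|\tau|$, the expansion of $S$ shows that $e^\tau S$ is a normal graph over $S$. The graph function vanishes for $\tau=0$, and its $\tau$-derivatives are $O(r^{-2})$. So near $X$ the hypersurface $\Sigma$ is the graph, over the minimal hypersurface $\ell(y_0)S\times\R$, of a function with scaled $C^k$ norms at most $C_k\eps f_\ell r/h$. This gives the first two assertions.

Use this graph to identify the two hypersurfaces near $X$. Since $f_\ell\leq r$, the coefficients of their operators $r^2L$ differ by at most $C\eps r/h$ in scaled coordinates. Moreover, $u$ differs from the function obtained by freezing $y=y_0$ by at most $C(\eps r/h)\ell^ah^b(r/\ell)^m$ in the scaled $C^2$ norm. This gives \eqref{eq_freeze}.
\end{proof}

Put $\omega=(\ell/r)^{1/2}+r/h\leq C$, and define
\[
\|u\|=\sup_\Sigma\frac{|u|_{2,1/2}}{f_\ell},\qquad \|F\|'=\sup_\Sigma\frac{r^2|F|_{0,1/2}}{\omega f_\ell}.
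\]

\begin{proposition}\label{prop_linear}
If $\eps$ is small and $\|F\|'<\infty$, then the problem $Lu=F$, $u|_{\partial\Sigma}=0$ has a unique solution with $\|u\|<\infty$. It satisfies $\|u\|\leq C\|F\|'$.
\end{proposition}

\begin{proof}
Fix $\kappa>0$ with $\kappa u_1\leq rf$ on $S$, and let
\[
\Phi=2f_\ell+\ell\,u_2(x/\ell)-\kappa\ell^2h^{-1}u_1(x/\ell).
\]
Then $f_\ell\leq\Phi\leq Cf_\ell$, because $r\leq h$. By Lemmas \ref{lem_leaf} and \ref{lem_approx},
\[
L\Phi\leq\frac{f_\ell}{r^2}\Big(-\frac1{12}\Big(\frac\ell r\Big)^{1/2}-\kappa\frac rh+C\eps\frac rh\Big)\leq-c\,\omega\frac{f_\ell}{r^2}.
\]
The same computation shows that $L(\Phi/h)<0$. In particular, $L$ satisfies the maximum principle on compact subdomains. Solve the Dirichlet problem on $\Sigma\cap\{|y|\leq1-1/i\}$. The solutions are bounded by $C\|F\|'\Phi$, so Schauder estimates at scale $r$ give a limit with the asserted bound.

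If $F=0$ and $\|u\|<\infty$, then for each $\delta>0$ we have $|u|\leq\delta\Phi/h$ outside a compact set, and hence everywhere. So $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
Let $\theta>0$. By Lemma \ref{lem_approx} we have $\|H_\Sigma\|'\leq C\eps$. Since $f_\ell/r\leq C(\ell/r)^3\leq C\omega$, estimate \eqref{eq_Q} gives $\|Q(u)-Q(v)\|'\leq C(\|u\|+\|v\|)\|u-v\|$. So for small $\eps$, the map $u\mapsto L^{-1}(H_\Sigma+Q(u))$ is a contraction of a ball $\{\|u\|\leq c\}$ of fixed radius. The graph of its fixed point $u$ is minimal, and $\|u\|\leq C\eps$. Elliptic regularity gives $|u|_k\leq C_k\eps f_\ell$. If $\theta_i\to\theta>0$, then any subsequential limit of the corresponding solutions is a solution of norm at most $C\eps<c$. By uniqueness, $u$ depends continuously on $\theta$ in $C^\infty_{\rm loc}$.

Where $r\geq h/4$, the cylinder $\cC\times\R$ is the graph over $\Sigma$ of a function $u_{\cC}$ with $|u_{\cC}|_k\leq C_kf_\ell\leq C_k\eps r$. Let $\zeta$ be a fixed cutoff function of $r/h$ that equals $0$ for $r\leq h/4$ and $1$ for $r\geq h/2$. Let $M_\theta$ be the graph of $\tilde u=(1-\zeta)u+\zeta u_{\cC}$, continued by the regular part of $\cC\times\R$. Let $\Omega_\theta$ be the closed region that it bounds and that agrees with $E_0\times\R$ outside $V$.

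Since $|\tilde u|_k\leq C_k\eps r$, the hypersurface $M_\theta$ is embedded and regular at scale $r$. Near any of its points it is a graph of size at most $C\eps r$ over $\partial E_\ell\times\R$, with $\ell$ evaluated at that point. This gives (c).

The Euclidean mean curvature $H$ of $M_\theta$ is supported over $\{h/4\leq r\leq h/2\}$, where $|H|_k\leq C_k\ell^3h^{-4}$. Let $s$ be the signed distance to $M_\theta$, and let $\pi$ be the nearest point projection. Put
\[
\varphi_\theta=-\tfrac18\,s\,\xi\big(s/(h\circ\pi)\big)\,H\circ\pi,
\]
where $\xi$ is a fixed cutoff function that equals $1$ near $0$ and has small support. Then $M_\theta$ has mean curvature $e^{-\varphi_\theta}(H+8\partial_\nu\varphi_\theta)=0$ in the new metric. Moreover,
\[
|D^k\varphi_\theta|\leq C_k\ell^3h^{-3-k}\leq C(k,\eps)\,\theta^3e^{-1/(1-y^2)}.
\]
So $\varphi_\theta$ extends smoothly by zero. Together with the local continuity of $u$, this bound shows that $\varphi_\theta$ is continuous in $\theta\in[0,\eps^3]$. This proves (b).

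By Lemmas \ref{lem_leaf} and \ref{lem_approx}, the function $\tilde\psi=\ell^{-5/2}u_2(x/\ell)$ satisfies (d) on $\Sigma$. Where $r\geq h/4$ we have $(\ell/r)^{1/2}\leq2\eps$, and hence $|\tilde\psi-r^{-5/2}|_2\leq C\eps r^{-5/2}$. Transfer $\tilde\psi$ and $\zeta$ to the graph of $\tilde u$, and let $\psi_\theta=(1-\zeta)\tilde\psi+\zeta r^{-5/2}$. This changes $L\tilde\psi$ by at most $C\eps r^{-9/2}$, so (d) holds on the graph. On the rest of $M_\theta$ it follows from \eqref{eq_cone}.
\end{proof}

We now close up the cone. The use of a conformal factor for this purpose is in the spirit of \cite{Sma}. Choose a compact invariant region $Y\subset E_0\cap B_4$ that agrees with $E_0$ in $B_3$. We take its profile to be a smooth simple arc from the origin to the $q$-axis, so that $\partial Y\setminus\{0\}$ is smooth. On $\partial Y\setminus\{0\}$ choose positive invariant functions $\psi_*$ and $\chi_*$ with
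\[
\psi_*=r^{-5/2},\qquad \chi_*=r^{-2}-\tfrac14r^{-1}\qquad\text{for }r\leq3.
\]

\begin{lemma}\label{lem_background}
There is a smooth invariant metric $g_*$ on $\R^8$, Euclidean on $B_1$, for which $\partial Y\setminus\{0\}$ is minimal, $L\psi_*<0$ and $L\chi_*<0$.
\end{lemma}

\begin{proof}
Let $\zeta\geq0$ be an invariant function on $\partial Y$ that equals $0$ for $r\leq3/2$ and $1$ for $r\geq2$. Let $s$ be the signed distance to $\partial Y$. Take $g_*=e^{2\varphi}dx^2$, where $\varphi=-\frac17Hs+\Lambda\zeta s^2$, cut off in a thin neighborhood of $\partial Y\cap\{r\geq3/2\}$. Then $\partial Y\setminus\{0\}$ is minimal. Its Jacobi operator is $L_0-14\Lambda\zeta$, where $L_0$ does not depend on $\Lambda$ and is the operator of the cone for $r<3$. The inequalities hold for $r\leq2$ by \eqref{eq_cone}, and they hold for $r\geq2$ once $\Lambda$ is large.
\end{proof}

Let $T^{n-8}=(\R/2\mathbb Z)^{n-8}$, with first coordinate $y$ and remaining coordinates $z$, and let $U=B_5\times T^{n-8}$. For $j\geq1$ write
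\[
I_j=\big(\tfrac1{j+1},\tfrac1j\big)=(y_j-w_j,\,y_j+w_j),\qquad w_j=\tfrac1{2j(j+1)}.
\]
Let $\Theta=(\theta_j)$ be a sequence in $[0,\eps^3]$. Dilate the model of Theorem \ref{thm_local} with parameter $\theta_j$ by the factor $w_j$, center it at $(0,y_j)$, and extend it trivially in $z$. The resulting cusps $V_j$ are disjoint, and
\begin{equation}\label{eq_cusp}
V_j\subset\{y\in I_j,\ r<2\eps\dist(y,\partial I_j)\}.
\end{equation}
Let $\Omega_\Theta$ be obtained from $Y\times T^{n-8}$ by inserting the $j$-th model in $V_j$, for every $j$. Put
\[
\varphi_\Theta=\sum_j\varphi_{\theta_j}\Big(\frac x{w_j},\frac{y-y_j}{w_j}\Big),\qquad g_\Theta=e^{2\varphi_\Theta}(g_*+dy^2)+dz^2.
\]
We call $\Theta$ \emph{admissible} if $\varphi_\Theta$ is smooth and $\|\varphi_\Theta\|_{C^4}\leq\eps$. We write $\Omega_{\bf 0}=Y\times T^{n-8}$ and $g_{\bf 0}$ for the region and the metric given by the zero sequence.

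If $\Theta$ is admissible, then $M_\Theta=\partial\Omega_\Theta\cap\{r>0\}$ is minimal for $g_\Theta$ and regular at scale $r$. Define $\psi$ on $M_\Theta$ to be $\psi_*$ outside the cusps, and $w_j^{-5/2}$ times the transplanted function $\psi_{\theta_j}$ in $V_j$. For small $\eps$ we then have, with respect to $g_\Theta$,
\begin{equation}\label{eq_psi}
\psi\geq cr^{-5/2},\qquad|\psi|_2\leq Cr^{-5/2},\qquad L\psi\leq-cr^{-2}\psi .
\end{equation}
All these constants are independent of $\eps$ and $\Theta$.

\begin{lemma}\label{lem_blowup}
Let $\eps_i\to0$ and $\rho_i\to0$, and let $\Theta_i$ be admissible for $\eps_i$. Dilate by $\rho_i^{-1}$ about arbitrary points of the axis $\{r=0\}$. Then the metrics $g_{\Theta_i}$ converge in $C^4_{\rm loc}$ to the Euclidean metric, and a subsequence of the sets $\Omega_{\Theta_i}$ converges to $E_\ell\times\R^{n-8}$ for some $\ell\in[0,\infty]$.
\end{lemma}

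Here and below, closed sets converge in the sense of Kuratowski.

\begin{proof}
The first assertion follows from admissibility. By Theorem \ref{thm_local}(c), near the axis the slices of $\Omega_{\Theta_i}$ agree with $E_{\ell_i(y)}$ up to an error $C\eps_ir$, where $\ell_i\geq0$ is $\eps_i$-Lipschitz. After the dilation, a subsequence of the $\ell_i$ converges locally uniformly to a constant in $[0,\infty]$. Finally, $E_\ell$ depends continuously on $\ell\in[0,\infty]$.
\end{proof}

\section{Estimate for the distance to the limit}\label{sec_attract}

Our aim here is to show that $\Omega_\Theta$ attracts nearby flows, at a rate that does not depend on $\Theta$. We write $d=\dist_{g_\Theta}(\cdot,\Omega_\Theta)$.

\begin{theorem}\label{thm_attract}
There are $\eps,\eta,c>0$ and $C<\infty$ with the following property. Let $\Theta$ be admissible for $\eps$, and let $K_0\subset U$ be a mean convex domain on which $d\leq\eta$. Let $\{K_t\}$ be its level set flow in any closed manifold that contains a neighborhood of $K_0$ isometrically. Then $d\leq Ce^{-ct}$ on $K_t$. If moreover $\Omega_\Theta\subset K_0$, then $K_\infty=\Omega_\Theta$.
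\end{theorem}

Let $\Tr_m$ denote the sum of the $m$ smallest eigenvalues of a symmetric form. For a smooth function $F$ put
\[
\cH F=|\nabla F|\Div\frac{\nabla F}{|\nabla F|}\quad\text{where }\nabla F\neq0,\qquad \cH F=\Tr_{n-1}\nabla^2F\quad\text{where }\nabla F=0.
\]
In both cases $\cH F\geq\Tr_{n-1}\nabla^2F$. The indicator function of the spacetime track of a level set flow is a viscosity subsolution of the level set equation \cite{CGG,Ilm92}. Explicitly, suppose that a smooth function $F(X,t)$, restricted to $\{(X,t):X\in K_t,\ t\leq t_1\}$, has a local maximum at $(X_1,t_1)$ with $t_1>0$. Then $\partial_tF\geq\cH F$ at that point. We use this in the following form.

\begin{lemma}\label{lem_decay}
Let $\{K_t\}$ be a mean convex level set flow, let $G$ be a closed set, and let $\lambda>0$. Let $F$ be continuous on $K_{t_0}\cap G$ and nonpositive on $K_{t_0}\cap\partial G$. Assume that at each point of $K_{t_0}\cap G$ where $F>0$, the function $F$ is smooth in a neighborhood and $\cH F>\lambda F$. Then
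\[
F\leq e^{-\lambda(t-t_0)}\max_{K_{t_0}\cap G}F_+\qquad\text{on }K_t\cap G,\text{ for }t\geq t_0.
\]
\end{lemma}

\begin{proof}
Otherwise $e^{\lambda t}F$ attains a positive maximum over $\{(X,t):X\in K_t\cap G,\ t_0\leq t\leq t_1\}$ at a time later than $t_0$, for some $t_1$. Since $K_t\subset K_{t_0}$, the maximum point is not in $\partial G$. There we get $\lambda F\geq\cH F$, a contradiction.
\end{proof}

Following White \cite{Whi16}, a closed set $Z\subset\R^{m+1}$ is an \emph{$(m,0)$ set} if $\Tr_mD^2F\leq0$ at every local maximum of $F|_Z$, for every smooth $F$. It suffices to test strict local maxima, so this property passes to limits. White proves two barrier principles for such sets. First, $\cH F\leq0$ at a local maximum of $F|_Z$. Second, if $Z$ lies locally on one side of a smooth connected minimal hypersurface and touches it, then $Z$ contains that hypersurface.

The next proposition is related to the Liouville theorems for minimal hypersurfaces in \cite{Sim21,EdS}. It assumes faster decay, but no regularity or area bound. The last step of its proof is a version, for these sets, of Simon's strict maximum principle \cite{Sim87}.

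\begin{proposition}[Liouville theorem]\label{prop_liouville}
Let $Z\subset\R^8\times\R^{n-8}$ be an $(n-1,0)$ set, and let $\ell\in[0,\infty]$. Suppose that $\dist(x,E_\ell)\leq C|x|^{-5/2}$ for all points $(x,v)\in Z$ with $|x|>1$. Then $Z\subset E_\ell\times\R^{n-8}$.
\end{proposition}

\begin{proof}
If $\ell=\infty$, the hypothesis holds for every finite $\ell$, and $\bigcap_\ell E_\ell=\emptyset$. So we may assume that $\ell<\infty$.

Let $Z'\subset\R^8$ be the closure of the projection of $Z$. We claim that $Z'$ is a $(7,0)$ set. Suppose that $F|_{Z'}$ has a strict local maximum at $x_0$, and that $\Tr_7D^2F(x_0)>0$. For small $\delta>0$, the function $F(x)-\delta(1+|v|^2)^{1/2}$ has a local maximum on $Z$ at a point whose projection tends to $x_0$ as $\delta\to0$. Its Hessian there tends to $D^2F(x_0)\oplus0$. The largest eigenvalue of $D^2F(x_0)$ is positive, so $\Tr_{n-1}(D^2F(x_0)\oplus0)=\Tr_7D^2F(x_0)>0$. This is a contradiction.

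For $b\leq0$ let $R_b=E_{-b}$. For $b>0$ let $R_b$ be the closure of the complement of the image of $E_b$ under the interchange of $x'$ and $x''$. These regions increase with $b$. Each $x$ lies on exactly one boundary $\partial R_{b(x)}$, and $b(x)$ is continuous. Near infinity, $\partial R_b$ is the graph of $b^3r^{-2}+O(r^{-3})$ over $\cC$. Since $5/2>2$, the set $Z'\setminus R_b$ is bounded for every $b>-\ell$.

Suppose that $Z'\not\subset E_\ell$. Then $b(x)$ attains a maximum $b_*>-\ell$ on $Z'$, and $Z'\cap\partial R_{b_*}$ is compact. The smooth part of $\partial R_{b_*}$ is connected and unbounded, so by the second barrier principle it is disjoint from $Z'$. Hence $b_*=0$, $Z'\subset\{p\leq q\}$ and $Z'\cap\cC=\{0\}$.

It remains to exclude contact at the vertex. For $0<\mu<1$,
\begin{equation}\label{eq_lines}
\cH(p-\mu q)=\frac3p-\frac{3\mu}q>0\qquad\text{where }0<p\leq q.
\end{equation}
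Choose $\mu\in(0,1)$ with $p\leq\mu$ on the compact set $Z'\cap\{q=1\}$. By \eqref{eq_lines}, the function $p-\mu q$ cannot have a positive maximum on $Z'\cap\{q\leq1\}$. Thus $p\leq\mu q$ there.

Let $\mu_0\leq\mu$ be the upper limit of $p/q$ as $x\to0$ in $Z'\setminus\{0\}$, with $\mu_0=0$ if the origin is isolated. If $\mu_0>0$, then suitable dilates of $Z'$ converge to a $(7,0)$ set in $\{p\leq\mu_0q\}$ that contains a unit vector with $p=\mu_0q$. This contradicts \eqref{eq_lines}. So $\mu_0=0$, and $F=4p^2-q^2$ has a local maximum on $Z'$ at the origin. But $\Tr_7D^2F=16>0$.
\end{proof}

We now deduce that control outside a tube gives better control inside it, one unit of time later.

\begin{proposition}\label{prop_inner}
Given $\Lambda<\infty$ and $\sigma>0$, there is $\eps_0>0$ such that the following holds if $\eps,\rho\leq\eps_0$ and $\Theta$ is admissible for $\eps$. Let $\{K_t\}$ be a mean convex level set flow in $(U,g_\Theta)$. If $d\leq\Lambda\rho^{7/2}r^{-5/2}$ on $K_t\cap\{r\geq\rho\}$, then $d\leq\sigma\rho$ on $K_{t+1}\cap\{r\leq\rho\}$.
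\end{proposition}

\begin{proof}
Suppose that we have counterexamples with $\eps_i,\rho_i\to0$, times $t_i$, and points $X_i$ at which the conclusion fails. Translate $t_i$ to $0$, and dilate parabolically by $\rho_i^{-1}$ about the projection of $X_i$ to the axis. Call the resulting flows $K^i_s$. Pass to a subsequence such that $X_i\to X$, the conclusion of Lemma \ref{lem_blowup} holds, and $K^i_m\to Z_m$ for each integer $m\geq0$.

The sets $Z_m$ decrease. Their intersection $Z$ contains $X$, since $X_i\in K_s^i$ for $s\leq\rho_i^{-2}$. Also $X\notin E_\ell\times\R^{n-8}$, and $Z$ satisfies the decay hypothesis of Proposition \ref{prop_liouville}. So we obtain a contradiction once we show that $Z$ is an $(n-1,0)$ set.

If it is not, there are a closed ball $G$ centered at a point $X_0\in Z$ and a smooth function $F$ with
\[
F(X_0)>0,\qquad F<0\text{ on }Z\cap\partial G,\qquad\Tr_{n-1}D^2F>0\text{ on }G.
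\]
By compactness, $F<0$ on $Z_m\cap\partial G$ for some $m$, and hence on $K^i_m\cap\partial G$ for large $i$. Since the metrics converge, there is $\lambda>0$ such that $\cH F>\lambda F$ on $G$ in the $i$-th metric, for all large $i$. Lemma \ref{lem_decay} gives $F\leq e^{-\lambda(m'-m)}\max_GF$ on $K^i_{m'}\cap G$, for every integer $m'\geq m$. As $X_0\in Z_{m'}$, the same bound holds for $F(X_0)$. For large $m'$ this is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_attract}]
Since $M_\Theta$ is regular at scale $r$, the nearest point projection $\pi$ to $M_\Theta$ is smooth on $\{0<d<2c_1r\}$, for a uniform $c_1>0$. Define $W=d/(\psi\circ\pi)$ there, and $W=0$ on $\Omega_\Theta$. By \eqref{eq_psi}, $W$ is comparable to $dr^{5/2}$. The level set $\{W=a\}$ is the normal graph of $a\psi$. By \eqref{eq_graph}, \eqref{eq_Q} and \eqref{eq_psi}, its mean curvature is at least $cdr^{-2}-Cd^2r^{-3}$. Also $|\nabla W|\geq1/(\psi\circ\pi)$ and $r\leq5$. After decreasing $c_1$, we obtain
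\begin{equation}\label{eq_W}
\cH W>\lambda W\qquad\text{on }\{0<d\leq c_1r\}.
\end{equation}
The constants $c_1$ and $\lambda>0$ are independent of $\eps$ and $\Theta$.

Consider the statement
\[
\mathcal A(\rho,t):\qquad d\leq c_1r\quad\text{and}\quad W\leq\rho^{7/2}\qquad\text{on }K_t\cap\{r\geq\rho\}.
\]
It implies the hypothesis of Proposition \ref{prop_inner}, with a uniform $\Lambda$. Put $a=\frac12(\rho/2)^{7/2}$. Choose a uniform $\sigma\in(0,1)$ so small that $d\leq\sigma\rho$ and $\rho/2\leq r\leq\rho$ together imply $d\leq c_1r$ and $W\leq a$. Now fix $\eps$ and $\rho_0$, both at most $\eps_0(\Lambda,\sigma)$, and define $T$ by $e^{-\lambda T}=2^{-9/2}$. We claim that
\begin{equation}\label{eq_step}
\mathcal A(\rho,t)\ \Longrightarrow\ \mathcal A(\rho/2,\,t+1+T)\qquad\text{for }\rho\leq\rho_0.
\end{equation}
Indeed, Proposition \ref{prop_inner} gives $d\leq\sigma\rho$ on $K_{t+1}\cap\{r\leq\rho\}$. This takes care of the points with $\rho/2\leq r\leq\rho$. It also shows that $W-a\leq0$ on $K_{t+1}\cap\{r=\rho\}$. The bound $d\leq c_1r$ for $r\geq\rho$ persists because the flow is decreasing. So by \eqref{eq_W} we may apply Lemma \ref{lem_decay} to $F=W-a$ and $G=\{r\geq\rho\}$. It gives
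\[
W\leq a+e^{-\lambda T}\rho^{7/2}=(\rho/2)^{7/2}\qquad\text{on }K_{t+1+T}\cap\{r\geq\rho\},
\]
which proves \eqref{eq_step}.

If $\eta$ is small, then $\mathcal A(\rho_0,0)$ holds. Hence $\mathcal A(2^{-m}\rho_0,m(1+T))$ holds for all $m$. Finally, $\mathcal A(\rho,t)$ and Proposition \ref{prop_inner} give $d\leq C\rho$ on all of $K_{t+1}$. This proves the exponential estimate.

For the last assertion it suffices, by the maximality of the level set flow, to show that the constant family $\Omega_\Theta$ satisfies the avoidance principle. Suppose that a smooth compact flow, initially disjoint from $\Omega_\Theta$, touches it for the first time at a point $X$. The strong maximum principle excludes $X\in M_\Theta$. So $X$ lies on the axis, and its coordinate $y_X$ lies in no interval $I_j$ with $\theta_j>0$. By \eqref{eq_cusp}, near $X$ the interior of $\Omega_\Theta$ contains the open cone $\{p<q,\ r>|y-y_X|\}$. This cone contains a punctured $4$-plane through $X$, so it meets every smooth hypersurface through $X$. The smooth flow therefore met $\Omega_\Theta$ earlier, a contradiction.
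\end{proof}

\section{Existence of the initial domain}\label{sec_initial}

From now on $\eps$ and $\eta$ are the constants of Theorem \ref{thm_attract}. We next construct a ball that flows into a small neighborhood of $\Omega_{\bf 0}$.

\begin{proposition}\label{prop_initial}
Let $N$ be a closed manifold of dimension $n\geq9$. There are a mean convex domain $D\subset(U,g_{\bf 0})$, an embedding $U\subset N$, a metric $\bar g$ on $N$ that equals $g_{\bf 0}$ near $D$, a mean convex ball $K_0\supset D$, and $T_0<\infty$, such that:
\begin{enumerate}
\item $\Omega_{\bf 0}\subset\operatorname{Int}D$, and $D$ lies within distance $\eta/4$ of $\Omega_{\bf 0}$.
\item $K_{T_0}\subset D$, for every metric that agrees with $\bar g$ outside a fixed small neighborhood of the axis.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $D=D'\times T^{n-8}$, and construct $D'\subset(\R^8,g_*)$ from a leaf on the other side of the cone; compare \cite{Wan20}. Let $S^+\subset\{p>q\}$ be the mirror image of $S$, with normal pointing away from the origin. Transfer $f$ and $u_1$ to $S^+$. For small $\delta>0$ put $f_\delta=\delta f(x/\delta)\leq C\delta$, and consider the graph of
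\[
u=-\tfrac16\delta^2u_1(x/\delta)
\]
over $\delta S^+\cap B_{r_1}$. We have $|u|_2\leq Crf_\delta$, while the distance from $\delta S^+$ to $\cC$ is at least $cf_\delta$. So we can fix $r_1\in(0,1)$ such that the graph stays in $\{p>q\}$. Its mean curvature is at least $f_\delta/(6r)-Cf_\delta^2/r$, which is positive for small $\delta$.

On the annulus $r_1/4\leq r\leq r_1/2$, this hypersurface is the graph over $\cC$ of $\delta^3(\chi_*+o(1))$, where the error tends to zero in $C^2$ as $\delta\to0$. Use a fixed cutoff function to join it there to the graph of $\delta^3\chi_*$ over the rest of $\partial Y$. On this outer part the mean curvature is $\delta^3(-L\chi_*+o(1))>0$. The resulting hypersurface bounds a mean convex domain $D'$ that contains $Y$ in its interior and tends to $Y$ as $\delta\to0$. This gives the first assertion. The profile of $\partial D'$ is a simple arc from the $p$-axis to the $q$-axis, so $D'$ is isotopic to a round ball.

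The torus $T^{n-8}$ embeds in $\R^n$ with trivial normal bundle. So we can embed $U$ in the interior of a coordinate ball $K_0\subset N$. Then $D$ is a tubular neighborhood of a torus of codimension eight, and $K_0\setminus\operatorname{Int}D$ is simply connected. By \cite[Thm. 8.1]{Mil}, this cobordism can be built on the sphere $\partial K_0$ without handles of index $0$ or $1$. Turning it around, we get a Morse function $F$ that increases from $0$ on $\partial D$ to a constant on $\partial K_0$, and whose critical points are interior and have index at most $n-2$. We may assume that near $\partial D$, on both sides, $F$ is the signed distance for $g_{\bf 0}$.

Extend $g_{\bf 0}$ from a neighborhood of $D$ to $N$. At each critical point the Hessian of $F$ has at least two positive directions. Making the metric small in those directions, we arrange that $\Tr_{n-1}\nabla^2F>0$ there. Choose $\delta_1>0$ such that the collar $\{|F|\leq2\delta_1\}$ of $\partial D$ is disjoint from $\Omega_{\bf 0}$ and $\cH F>0$ on it. Multiplying the metric by $e^{2\chi(F)}$ changes $\cH F$ to
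\[
e^{-2\chi}\big(\cH F+(n-1)\chi'|\nabla F|^2\big).
\]
Choose $\chi$ nondecreasing, zero for $F\leq\delta_1$, and with $\chi'$ large for $F\geq2\delta_1$. Then $\cH F\geq c>0$ on $K_0\cap\{F\geq-\delta_1\}$. Extend this metric from $K_0$ to a metric $\bar g$ on $N$. The ball $K_0$ is mean convex. Apply Lemma \ref{lem_decay} to $F+\delta_1$, with $G$ the closure of the union of $N\setminus D$ and $\{|F|\leq\delta_1\}$. This gives the second assertion.
\end{proof}

\section{Prescribing the singular times}\label{sec_times}

It remains to choose the amplitudes $\theta_j$. We only use admissible sequences with $\theta_j=0$ for $j<j_0$. If $j_0$ is large, the cusps $V_j$ with $j\geq j_0$ lie in the neighborhood of the axis from Proposition \ref{prop_initial}, we have $\Omega_\Theta\subset D$, and $d\leq\eta$ on $D$. Equip $N$ with the metric that equals $g_\Theta$ on $D$ and $\bar g$ elsewhere, and let $K^\Theta_t$ be the flow of the ball $K_0$. It contains the flow of $D$, and $K^\Theta_{T_0}\subset D$. So Theorem \ref{thm_attract} gives
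\begin{equation}\label{eq_conv}
K^\Theta_\infty=\Omega_\Theta,\qquad d\leq Ce^{-ct}\quad\text{on }K_t^\Theta\quad\text{for }t\geq T_0,
\end{equation}
with constants independent of $\Theta$ and $j_0$.

Consider the round $4$-spheres
\[
\Gamma_j=\{x'=0,\ z=0,\ |x''|^2+(y-y_j)^2=w_j^2\}.
\]
They avoid all the cusps, so they lie in $\Omega_\Theta$ for every $\Theta$. For $j\geq j_0$ define
\[
\tau_j(\Theta)=\sup\big\{t\geq0:\ [\Gamma_j]\in\operatorname{span}\{[\Gamma_i]:j_0\leq i<j\}\ \text{ in }H_4(K^\Theta_t)\big\}.
\]
The condition in braces is preserved when $K_t^\Theta$ is replaced by a larger set. It holds for small $t$, when $K_t^\Theta$ is a ball. So $\tau_j\in(0,\infty]$, and the condition holds for $t<\tau_j$ and fails for $t>\tau_j$.

\begin{proposition}\label{prop_tau}
The times $\tau_j$ have the following properties.
\begin{enumerate}
\item If $\tau_j(\Theta)<\infty$, then it is a singular time.
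\item If $\theta_j=0$, then $\tau_j(\Theta)=\infty$. Otherwise $\tau_j(\Theta)\leq C_1\big(1+\log\frac1{\theta_jw_j}\big)$, where $C_1$ is independent of $\Theta$, $j$ and $j_0$.
\item $\tau_j\in(0,\infty]$ depends continuously on $g_\Theta$ in the $C^\infty$ topology.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\tau_j$ were a regular time, then $K_{\tau_j+\delta}\subset K_{\tau_j-\delta}$ would be a homotopy equivalence for small $\delta$. This contradicts the definition of $\tau_j$.

If $\theta_j=0$, then $\Gamma_j$ bounds a $5$-ball in $\Omega_\Theta$. Let $\theta_j>0$, and put $P_j=\{x''=0,\ y=y_j\}\subset U$. By Theorem \ref{thm_local}(c), every point of $\Omega_\Theta$ with $|y-y_j|\leq w_j/2$ has $q\geq c\theta_jw_j$. So $d\geq c\theta_jw_j$ on $P_j$. By \eqref{eq_conv}, we have $K^\Theta_t\subset U\setminus P_j$ as soon as $t\geq C_1(1+\log\frac1{\theta_jw_j})$. The projection $(x,y,z)\mapsto(x'',y)$ then induces a map
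\[
H_4(K^\Theta_t)\to H_4\big((\R^4\times\R/2\mathbb Z)\setminus\{(0,y_j)\}\big)\cong\mathbb Q .
\]
It sends $[\Gamma_j]$ to a generator and every other $[\Gamma_i]$ to zero. Hence $\tau_j\leq t$.

For continuity, let $g_i\to g$ be metrics of our family, with flows $K^i_t$ and $K_t$. It is enough to show that, for fixed $t\geq 0$ and $\delta>0$,
\begin{equation}\label{eq_sandwich}
K^i_{t+\delta}\subset K_t\quad\text{and}\quad K_{t+\delta}\subset K^i_t\qquad\text{for large }i.
\end{equation}
Solve the level set equation with fixed continuous initial data, positive in $\operatorname{Int}K_0$ and negative outside $K_0$. Call the solutions $v_i$ and $v$, so that $K_t=\{v(\cdot,t)\geq0\}$ and likewise for $K^i_t$. By the stability and uniqueness of viscosity solutions, $v_i\to v$ uniformly on bounded time intervals. Now $v(\cdot,t+\delta)<0$ on the compact set $N\setminus\operatorname{Int}K_t$, which gives the first inclusion. The initial data have a positive lower bound on $K_\delta$. By comparison, $v(\cdot,t)$ has the same lower bound on $K_{t+\delta}$, which gives the second.
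\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Put $\bar\theta_j=e^{-t_j/(2C_1)}$. Since $t_j/\log j\to\infty$, these numbers decay faster than any power of $j$. By Theorem \ref{thm_local}(b), if $\theta_j\leq\bar\theta_j$, then the $j$-th term of $\varphi_\Theta$ has $C^k$ norm at most $C(k,\eps)\bar\theta_j^3w_j^{-k}$. This is summable for every $k$. So for large $j_0$, every element of the cube
\[
\mathcal Q=\prod_{j\geq j_0}[0,\bar\theta_j]
\]
is admissible, and $\Theta\mapsto g_\Theta$ is continuous from the product topology to $C^\infty$. Increasing $j_0$, we may also assume that $C_1(1+\log(1/w_j))<t_j/2$ for $j\geq j_0$. By Proposition \ref{prop_tau}, each $\tau_j$ is continuous on $\mathcal Q$, and
\begin{equation}\label{eq_faces}
\tau_j>t_j\quad\text{if }\theta_j=0,\qquad\qquad\tau_j<t_j\quad\text{if }\theta_j=\bar\theta_j.
\end{equation}
Define a continuous map $\mathcal Q\to\mathcal Q$ whose $j$-th component is the point of $[0,\bar\theta_j]$ nearest to
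\[
\theta_j+\arctan\tau_j(\Theta)-\arctan t_j .
\]
By the Schauder--Tychonoff theorem it has a fixed point $\Theta$. By \eqref{eq_faces}, no coordinate of $\Theta$ is an endpoint of its interval. Hence $\tau_j(\Theta)=t_j$ for all $j\geq j_0$.

By Proposition \ref{prop_tau}, these times are singular. By the definition of $\tau_j$, the classes $[\Gamma_j]$ with $j\geq j_0$ and $t_j<t$ are linearly independent in $H_4(K_t)$, and they come from $K_\infty$. The third assertion is \eqref{eq_conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_growth}]
By \cite[Sec. 5]{HH}, the arrival time $u$ of a mean convex flow is locally Lipschitz on $K_0\setminus K_\infty$, with $|\nabla u|\leq Ce^{\rho u}$ for some constants $C$ and $\rho$. So the distance between $K_{t+1}$ and $\partial K_t$ is at least $\delta=ce^{-\rho t}$. Subdivide a fixed triangulation of $N$ into at most $C\delta^{-n}$ simplices of diameter less than $\delta$. The closed simplices that meet $K_{t+1}$ form a complex lying between $K_{t+1}$ and $K_t$. Thus $\beta(t)\leq Ce^{n\rho t}$.

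For the converse, let $t_j=\inf\{t\geq1:\gamma(t+1)+t\geq j\}$. Then $j\leq\gamma(t_j+2)+t_j+1$, so $t_j/\log j\to\infty$. For $t\geq2$, every $j\leq\gamma(t)+t-1$ has $t_j<t$. The map in Theorem \ref{thm_main} factors through $H_4(K_{t+1})$. Therefore $\beta(t)\geq\gamma(t)+t-1-j_0$, which exceeds $\gamma(t)$ for large $t$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor_generic} and \ref{cor_morse}]
By Theorem \ref{thm_main}, any set $Z$ with $K_\infty\subset Z\subset K_t$ satisfies
\begin{equation}\label{eq_between}
\dim H_4(Z)\geq\#\{j\geq j_0:t_j<t\}.
\end{equation}
We showed in Section \ref{sec_attract} that the constant family $K_\infty$ satisfies the avoidance principle. So $K_\infty\subset K'\subset K_0$ implies $K_\infty\subset K'_t\subset K_t$, and \eqref{eq_between} gives $\dim H_4(K'_t)\to\infty$. If all large times were regular, the compact domains $K'_t$ would eventually be diffeomorphic to one another, which is impossible. The conditions $K_\infty\subset\operatorname{Int}K'$ and $K'\subset\operatorname{Int}K_0$ are open, and they hold for the mean convex domains $K_t$ with small $t>0$. This proves Corollary \ref{cor_generic}.

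Finally, suppose that a proper smooth function $F:K_0\setminus K_\infty\to[0,\infty)$ has no large critical values. For large $s$, the sets $K_\infty\cup\{F\geq s\}$ are then compact domains diffeomorphic to one another. They shrink to $K_\infty$, so each $K_t$ contains one of them. This contradicts \eqref{eq_between}.
\end{proof}

\end{document}
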